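# Beating Two for Dynamic Matching, Deterministically and in Polylogarithmic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Roghani, Saberi and Wajc gave the first deterministic dynamic matching algorithm with approximation ratio below $2$ and sublinear worst-case update time. Their bound of $O(m^{3/8})$ was soon lowered to $O(m^{1/4})$. In general graphs, faster algorithms with ratio below $2$ have needed randomness and an oblivious adversary, and at update time $n^{1/k}$ their advantage over $2$ is exponentially small in $k$.

For every $k\ge2$ we give a deterministic $(2-1/k+\epsilon)$-approximate algorithm with worst-case update time $m^{1/(2k)}\cdot\mathrm{poly}(k,1/\epsilon,\log n)$. In particular, a $\left(2-\Omega\left(\frac{\log\log n}{\log n}\right)\right)$-approximate matching can be maintained deterministically in polylogarithmic worst-case time. A sharper analysis gives ratio $1.604$ in time $\tilde O(m^{1/6})$. These bounds also improve on the known randomized trade-offs.

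The algorithm groups edges by age and sparsifies each group by a primal-dual rule. Its ratio is the value of a one-dimensional optimization problem, which we show to be $2-(2+o(1))/k$.

## 1 Introduction

In the dynamic matching problem, a graph with $n$ vertices, at most $m$ edges and maximum degree at most $\Delta$ undergoes edge insertions and deletions. The task is to keep a matching of nearly maximum size while spending little time on each update.

The folklore solution keeps a maximal matching, which gives ratio $2$ in $O(n)$ worst-case time. Roghani, Saberi and Wajc [RSW22] were the first to improve both bounds deterministically, with ratio $1.999999$ in $O(m^{3/8})$ worst-case time. Grandoni, Schwiegelshohn, Solomon and Uzrad [GSSU22] and Kiss [Kis22] then obtained ratio $3/2+\epsilon$, the former in $O_\epsilon(m^{1/4})$ time. To our knowledge, no polynomially faster deterministic algorithm with ratio at most $2$ was known for general graphs, even with amortization.

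More is known against an oblivious adversary. Behnezhad, Łącki and Mirrokni [BŁM20] achieve ratio $2-2^{-O(k)}$ in time $\tilde O(\Delta^{1/k})$. Behnezhad and Khanna [BK22] give a family of trade-offs with time $\tilde O(\min\{\Delta,\sqrt m\}^{1/k})$, which has the best known ratios for $k=3,4$. This leaves two questions: whether these running times need randomness, and whether the advantage over $2$ must decay exponentially.

### 1.1 Results

The answer to both questions is no. Our guarantee is stated through a constant $\rho_k$, defined in Section 3.

> **Theorem 1.1 (Main theorem).** For every integer $k\ge2$ and every $\epsilon\in(0,1)$, there is a deterministic $(\rho_k+\epsilon)$-approximate dynamic matching algorithm for general graphs with worst-case update time
> $$\min\{\Delta,\sqrt m\}^{1/k}\cdot\mathrm{poly}(k,1/\epsilon,\log n),$$
> where $\rho_k\le 2-1/k$.

For example, the ratio $1.999999$ of [RSW22] is reached with exponent $10^{-6}$ in place of $3/8$. Taking $k=\lceil\log n/\log\log n\rceil$ and $\epsilon=1/(2k)$ gives the following.

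**Corollary 1.2.** A $\left(2-\Omega\left(\frac{\log\log n}{\log n}\right)\right)$-approximate matching can be maintained deterministically in $\mathrm{polylog}\,n$ worst-case update time.

Our second theorem determines $\rho_k$ asymptotically.

**Theorem 1.3.** We have $\rho_2=3/2$ and $\rho_3\le(5+\sqrt2)/4<1.604$. As $k\to\infty$, we have $\rho_k=2-(2+o(1))/k$.

| Approx. | Update time | Deterministic | Reference |
|---|---|---|---|
| $1.999999$ | $O(m^{3/8})$ | yes | [RSW22] |
| $3/2+\epsilon$ | $O_\epsilon(m^{1/4})$ | yes | [GSSU22] |
| $1.643$ | $\tilde O(m^{1/6})$ | no | [BK22] |
| $1.604$ | $\tilde O(m^{1/6})$ | yes | **This work** |
| $1.880$ | $\tilde O(m^{1/8})$ | no | [BK22] |
| $1.75+\epsilon$ | $\tilde O_\epsilon(m^{1/8})$ | yes | **This work** |
| $2-2^{-O(k)}$ | $\tilde O(\Delta^{1/k})$ | no | [BŁM20] |
| $2-(2-o(1))/k$ | $\tilde O_k(\Delta^{1/k})$ | yes | **This work** |
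| $2+\epsilon$ | $\mathrm{poly}(\log n,1/\epsilon)$ | yes | [Kis22] |
| $2-\Omega(\log\log n/\log n)$ | $\mathrm{polylog}\,n$ | yes | **This work** |

*Table 1: Worst-case update times in general graphs. The randomized algorithms assume an oblivious adversary.*

**What remains open.** One would most like a *fixed* ratio below $2$ in polylogarithmic time. We neither prove nor refute that this is possible. Theorem 1.3 shows that a better choice of price schedule cannot give it, but this is not a lower bound for dynamic algorithms in general.

### 1.2 The Approach in Brief

**Warm-up: insertions in batches.** Suppose that the edges arrive in $k$ batches, and that we may keep only a few edges from each batch but the last. We give each vertex a price in $[0,1]$ that never decreases, and we drop an edge once the prices of its endpoints sum to $1$. Price increases are paid for by weights on the kept edges.

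If each edge splits its weight evenly between its endpoints, a vertex needs load $2$ to reach price $1$, and the ratio is $2$. We instead favor the endpoint whose price is higher *at the end of the batch*, by an amount that depends on the batch. With suitable splits, every vertex needs load at most $2-1/k$, however its price evolves.

**Handling deletions.** Suppose that the maximum matching has size about $\nu$. In batch $i$ we cap the weight of an edge at $1/\beta_i$, and we pass the edges that reach the cap on to the next batch. About $\nu\beta_i$ edges are passed on, and the weights are barely affected by the next $\epsilon\nu\beta_i$ updates. So level $i$ can be rebuilt that rarely, from about $\nu\beta_{i-1}$ edges. Caps that grow by a factor $\Delta^{1/k}$ per level give the claimed time.

**Handling odd cycles.** The fractional matching in our analysis has tiny values outside a single integral matching. It therefore nearly satisfies the odd-set constraints, and general graphs cost nothing extra.

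### 1.3 Related Work

**Dynamic matching.** Periodic rebuilding goes back to Gupta and Peng [GP13], who obtain ratio $1+\epsilon$ in $O_\epsilon(\sqrt m)$ time. Hierarchies of rebuilds appear in [BK22, Kis22, AKK25]. Our hierarchy is closest to that of [BK22], whose levels come from random sampling and are modeled on the edge-degree constrained subgraphs of [BS16].

For bipartite graphs, a ratio below $2$ in time $n^\delta$ was already possible without an oblivious adversary [BHN16, Waj20, BK21]. A maximal matching can be maintained deterministically in $n^{1/2+o(1)}$ amortized time [CKS26]. The *size* of the maximum matching can be estimated within a constant below $2$ in polylogarithmic time, using randomness [Beh23, BKSW23]. The $(1+\epsilon)$-approximate algorithms of [BG24, AKK25] have running times governed by ordered Ruzsa–Szemerédi graphs, and are not known to run in time $n^{1-\Omega(1)}$.

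**Online and streaming matching.** Lee and Singla [LS20] introduced the batch model, with competitive ratio $1/2+2^{-O(k)}$. Gamlath et al. [GKMSW19] proved an upper bound of $1/2+O(1/k)$, and our lower bound on $\rho_k$ adapts their dual solution. Wajc [Waj26] recently showed that the optimal ratio for fractional matching under edge arrivals is $1/2+\Theta(1/n)$.

Price-dependent splitting of edge weights is a standard online technique (see [WW15]). Feng and Niazadeh [FN20] use batch-dependent rules for vertex arrivals. The martingale in Section 3.1 was suggested by the random walks in the streaming lower bound of Assadi, Jiang and Xiang [AJX26].

## 2 Preliminaries

**Problem statement.** The graph starts empty, and $G_t$ is the graph after $t$ updates. The bounds $m$ and $\Delta$ are known in advance; one may always take $\Delta=n$. We write $\mu(G)$ for the maximum matching size, which changes by at most one per update. After each update the algorithm returns a pointer to an explicitly stored matching $M$. It is $\rho$-approximate if $\mu(G_t)\le\rho|M|$ always holds. We assume without loss of generality that $1/\epsilon$ is an integer and $\epsilon\le1/10$.

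We log the updates and store the edges in a persistent balanced search tree [DSST89]. This costs $O(\log n)$ worst-case time per update, and lets us search or enumerate past versions $G_t$.

**The double cover.** The bipartite graph $\hat G$ has a left copy $v'$ and a right copy $v''$ of every vertex $v$. For each edge $uv$ of $G$ it has the two edges $u'v''$ and $v'u''$, which we call the *arcs* of $uv$.

**Known tools.** We use four facts. The last three are proved in Appendix A.

**Proposition 2.1 ([DP14]).** A $(1+\epsilon)$-approximate maximum matching of a graph with edge set $E$ can be computed deterministically in $O(|E|\epsilon^{-1}\log\epsilon^{-1})$ time.

**Proposition 2.2 (Small weights; cf. [ACCSW18, BKSW23]).** Let $x$ be a fractional matching in $H$, with $x_e\le\epsilon^2$ for all $e$ outside some matching. Then $\mu(H)\ge(1-\epsilon)\sum_ex_e$.

**Proposition 2.3 (Degree splitting; cf. [BK21]).** Let $C$ be a bipartite multigraph with multiplicities at most $2$, and let $D\ge2$ be a power of two. In $\tilde O(|C|\log D)$ time we can find a simple subgraph with at least $|C|/D$ edges, in which each vertex $v$ has degree at most $\lceil\deg_C(v)/D\rceil$.

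**Proposition 2.4 (Degree reduction; cf. [Sol18, RSW22]).** We can deterministically maintain a subgraph $G'\subseteq G$ of maximum degree $O(\sqrt m/\epsilon^2)$ with $\mu(G')\ge(1-\epsilon)^2\mu(G)$. Each update to $G$ takes $O(\log n)$ worst-case time and causes $O(1)$ updates to $G'$.

## 3 Pricing Batches of Edges

Throughout, $K=k-1$. In batch $i$, a vertex that ends at price $y$ will carry $1+r_i(y)$ units of load per unit of price increase. The next definition measures the load in excess of the price.

**Definition 3.1.** A *schedule* is a sequence of nonincreasing functions $r_1,\dots,r_K:(0,1]\to[0,\infty)$ with $r_i(y)\,r_i(1-y)\ge1$ for all $y\in(0,1)$. A *path* is a sequence $0=y_0\le y_1\le\dots\le y_K\le1$. Its *cost* is
$$\sum_{i=1}^K(y_i-y_{i-1})\,r_i(y_i),$$
where terms with $y_i=y_{i-1}$ are zero. The cost of a schedule is the supremum of the costs of all paths. We define $\rho_k$ as $1$ plus the infimum of the costs of all schedules.

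Telescoping gives a way to bound costs.

**Observation 3.2.** Suppose that functions $c_0,\dots,c_K$ on $[0,1]$ satisfy $c_K\ge0$ and
$$c_{i-1}(s)\ge(y-s)\,r_i(y)+c_i(y)\qquad\text{for all }i\text{ and all }0\le s\le y\le1.\tag{1}$$
Then the schedule has cost at most $c_0(0)$.

### 3.1 A schedule that beats two

**Lemma 3.3.** $\rho_k\le2-1/k$.

*Proof.* Let $T_1,\dots,T_K$ be independent and uniform on $[-1,1]$. Put $a_i=1/(k-i)$ and
$$Z_0=1-\frac1k,\qquad Z_i=Z_{i-1}\frac{1-a_i^2}{(1+a_iT_i)^2},\qquad W_i=Z_{i-1}\frac{1+a_i}{1+a_iT_i}.$$
The variable $W_i$ is positive and has no atoms. Define $r_i(y)=\sup\{z:\Pr[W_i\ge z]\ge y\}$. This function is nonincreasing, and $\Pr[W_i\ge r_i(y)]=y$.

*This is a schedule.* Induction on $i$ gives $Z_0\prod_{j<i}(1-a_j^2)=1/(1+a_i)$. Hence
$$W_i=(1+a_iT_i)^{-1}\prod_{j<i}(1+a_jT_j)^{-2}.$$
Since $(1+aT)(1-aT)\le1$, we get $W_i(T)\,W_i(-T)\ge1$. The vectors $T$ and $-T$ have the same law. So for $z=r_i(y)$ with $0<y<1$,
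$$\Pr[W_i\ge1/z]\ge\Pr[W_i\le z]=1-y,$$
which means that $r_i(1-y)\ge1/z$.

*Its cost.* Let $c_i(s)$ be the infimum of $\mathbb E[Z_i\chi]$ over random variables $\chi\in[0,1]$ with $\mathbb E\chi=1-s$. Then $c_0(0)=1-1/k$ and $c_K\ge0$, so it remains to check (1). Write $a=a_i$. For $0\le u\le 1$, except when $u=0$ and $a=1$, direct integration gives
$$\int_u^1\frac{1-a^2}{(1-a+2av)^2}\,dv=1-\frac{u(1+a)}{1-a+2au}.\tag{2}$$
In particular $\mathbb EZ_i\le\mathbb EZ_{i-1}$ (if $a=1$ then $Z_i=0$). This is (1) for $y=0$.

For $y>0$, let $z=r_i(y)$ and $A=\{W_i\ge z\}$. Condition on $T_1,\dots,T_{i-1}$, and let $u$ be the conditional probability of $A$. As a function of $T_i$, the variable $W_i$ is decreasing and equals $Z_{i-1}$ at $T_i=1$. So, up to a null set, $A$ is the event $T_i\le2u-1$. There are two cases.

- If $Z_{i-1}\ge z$, then $u=1$, and the conditional expectation of $Z_i\mathbf 1_{A^c}$ is $0=z-uz$.
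- If $Z_{i-1}<z$, then either $u=0$ and $a<1$, or $z=Z_{i-1}(1+a)/(1-a+2au)$. By (2), the conditional expectation of $Z_i\mathbf 1_{A^c}$ is $Z_{i-1}-uz$.

Since $\mathbb Eu=y$, we obtain
$$c_i(y)\le\mathbb E[Z_i\mathbf 1_{A^c}]=\mathbb E\min(Z_{i-1},z)-yz.$$
On the other hand, every $\chi\in[0,1]$ satisfies $Z_{i-1}\chi\ge\min(Z_{i-1},z)-z(1-\chi)$. Therefore $c_{i-1}(s)\ge\mathbb E\min(Z_{i-1},z)-sz$. Subtracting the two bounds gives (1). ∎

The randomness above serves only to show that a good schedule exists. The algorithm uses a finite table, which it computes deterministically. Let
$$N=3k/\epsilon^2,\qquad Y=\{0,1/N,2/N,\dots,1\}.$$

**Lemma 3.4.** In $\mathrm{poly}(k/\epsilon)$ time we can compute nonincreasing functions $r_1,\dots,r_K:Y\setminus\{0\}\to[\epsilon,2/\epsilon]$ such that $r_i(y)r_i(1-y)\ge1$ for $y\in Y\cap(0,1)$, and every path in $Y$ costs at most $\rho_k-1+4\epsilon$.

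*Proof.* Let $Q$ be the set of integer powers of $1+\epsilon$ in $[\epsilon/2,2/\epsilon]$. Consider the linear program with variables $r_i(y)\in[\epsilon,1/\epsilon]$ and $c_i(y)$ that minimizes $c_0(0)$. Its constraints are that each $r_i$ is nonincreasing, that $c_K\ge0$, that (1) holds on $Y$, and that
$$q\,r_i(y)+r_i(1-y)/q\ge2\qquad\text{for all }q\in Q,\ y\in Y\cap(0,1).$$

Take a schedule of cost at most $\rho_k-1+\epsilon$ and clip its values to $[\epsilon,1/\epsilon]$. This preserves the product condition and adds at most $\epsilon$ to the cost. Let $c_i(s)$ be the largest remaining cost of a path that is at $s$ after step $i$. By AM–GM the resulting solution is feasible, so the optimum is at most $\rho_k-1+2\epsilon$.

Now solve the program. Choosing $q\in Q$ within a factor $1+\epsilon$ of $\sqrt{r_i(1-y)/r_i(y)}$ shows that $r_i(y)r_i(1-y)\ge(1+\epsilon)^{-2}$. Multiplying all the $r_i$ by $1+\epsilon$ gives the table. ∎

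From now on, $r_i$ denotes this table.

### 3.2 Pricing one batch

The next lemma is our only matching-specific subroutine that involves the schedule. It is proved by an auction in the style of Bertsekas [Ber88].

**Lemma 3.5 (Pricing Lemma).** Let $B$ be a set of arcs, let $s_v\in Y$ be prices on the vertices of the double cover, let $i\le K$, and let $\beta$ be a positive integer. With $|B|\cdot\mathrm{poly}(k/\epsilon,\log n)$ operations we can compute $F\subseteq B$ and prices $y_v\in Y$ with $y_v\ge s_v$, where $y_v=s_v$ for vertices not touched by $B$, such that:

- **(P1)** Every arc $uv\in B\setminus F$ has $y_u+y_v\ge1-1/N$.
- **(P2)** $|F|/\beta\ge\sum_v(y_v-s_v)$.
- **(P3)** For every $v$ there is $z\in Y\cap[s_v,y_v]$ with
$$\deg_F(v)/\beta\le(z-s_v)(1+r_i(z))+1/\beta+\epsilon/k.$$

*Proof.* For $y\in Y$ with $y\ge s_v$, write $y^+=\min(1,y+1/N)$ and
$$\mathrm{cap}_v(y)=\Big\lceil\beta\max_{z\in Y\cap[s_v,y]}(z-s_v)(1+r_i(z))\Big\rceil.$$
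This is nondecreasing in $y$, and $\mathrm{cap}_v(s_v)=0$. The *sum* of an arc $uv$ is $y_u+y_v$.

*The auction.* Only vertices touched by $B$ take part. Start with $F=\emptyset$, with every left price equal to $1$, and with every right price $y_v$ equal to $s_v$. Apply the following rules for as long as possible.

- If a left vertex $u$ has $\deg_F(u)<\mathrm{cap}_u(y_u)$, add to $F$ an arc of $B\setminus F$ at $u$ with sum $1-1/N$. If there is none, lower $y_u$ by $1/N$.
- If a right vertex $v$ has $\deg_F(v)>\mathrm{cap}_v(y_v^+)$, remove from $F$ an arc at $v$ with sum $1$. If there is none, raise $y_v$ by $1/N$.

Each rule preserves the following invariants:

1. Arcs in $F$ have sum at most $1$, and arcs in $B\setminus F$ have sum at least $1-1/N$.
2. Left vertices satisfy $\deg_F(u)\le\mathrm{cap}_u(y_u^+)$, and right vertices satisfy $\deg_F(v)\ge\mathrm{cap}_v(y_v)$.

Prices also stay in range. The first rule does not apply when $y_u=s_u$. When the second rule applies with $y_v=1$, the vertex has an arc in $F$, and that arc has sum exactly $1$. So at termination (P1) holds, and every vertex satisfies
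$$\mathrm{cap}_v(y_v)\le\deg_F(v)\le\mathrm{cap}_v(y_v^+).\tag{3}$$

*Running time.* While the price of a left vertex is fixed, the sums of its arcs only grow, and arcs leave $F$ only at sum $1$. So an arc that it has passed over or added cannot become eligible before its price changes. Likewise, while the price of a right vertex is fixed, the sums of its arcs only shrink, and arcs enter $F$ only at sum $1-1/N$. Each vertex therefore scans its arcs at most once per price, for a total of $O(N|B|)$ steps.

*Property (P2).* Let $g(0)=0$, and let $g(y)=1/(1+r_i(y))$ for $y>0$. Then $g$ is nondecreasing, and the product condition gives $g(y)+g(1-y)\le1$. Hence $g(y_u)+g(y_v)\le1$ for all $uv\in F$. By (3),
$$|F|\ge\sum_vg(y_v)\deg_F(v)\ge\sum_vg(y_v)\,\mathrm{cap}_v(y_v)\ge\beta\sum_v(y_v-s_v).$$

*Property (P3).* Let $z$ attain the maximum in $\mathrm{cap}_v(y_v^+)$. If $z\le y_v$, the claim follows from (3). Otherwise $z=y_v+1/N$. Since $r_i$ is nonincreasing, replacing $z$ by $y_v$ lowers $(z-s_v)(1+r_i(z))$ by at most $(1+2/\epsilon)/N\le\epsilon/k$. ∎

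## 4 Sparsifier Maintenance

Fix a power of two $\nu\le n$. The structure in this section is responsible for the times $t$ at which $\nu\le\mu(G_t)<2\nu$.

Let $D$ be the least power of two that is at least $\max(2,\Delta^{1/k})$, and let $b$ be the least power of two that is at least $8k/\epsilon^2$. Set
$$\beta_i=bD^{k-i}\ \ (0\le i\le K),\qquad P_i=\nu D^{k-i}\ \ (1\le i\le K),\qquad P_k=\lceil\epsilon\nu\rceil.$$

### 4.1 The algorithm

**Jobs.** There are $k$ levels. Level $i$ starts a *job* at each time $t$ that is a multiple of $P_i$. The work of the job is spread evenly over updates $t,\dots,t+P_i-1$, and the job counts as finished at the end of this slot. Within an update, the levels are served in the order $1,\dots,k$. Jobs started at time $0$ have empty output and count as finished immediately.

The *parent* of a job at level $i\ge2$ is the job of level $i-1$ that had most recently finished when it started. The *chain* at time $t$ consists of the most recently finished job of level $k$ and its ancestors. Their start times $t_1\le\dots\le t_k\le t$ satisfy
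$$t_{i+1}-t_i\le2P_i,\qquad t-t_k\le2P_k-2\le2\epsilon\nu,\qquad t-t_i\le4P_i.\tag{4}$$
The last bound holds because $P_{i+1}\le P_i/2$.

**What a job computes.** A job at level $i\le K$ outputs a set of arcs $F_i$, a multiset of arcs $C_i$, and prices $y^i$. Each copy of an arc in $C_i$ stands for weight $1/\beta_i$. At level $1$ we take $F_0$, $C_0$ and $\hat G_{t_0}$ to be empty, and $y^0=0$. Given its parent's output, a job started at time $t_i$ does the following.

1. Form the batch
$$B_i=(F_{i-1}\cap\hat G_{t_i})\cup(\hat G_{t_i}\setminus\hat G_{t_{i-1}}).$$
Let $C_i^-$ be $C_{i-1}$ without the arcs that are absent from $\hat G_{t_i}$.
2. If $i\le K$, apply Lemma 3.5 to $B_i$, with old prices $y^{i-1}$ and $\beta=\beta_i$, to get $F_i$ and $y^i$. Apply Proposition 2.3 to $C_i^-$, and let $C_i$ be the multiset union of the result with $F_i$.
3. If $i=k$, let $H$ be the graph of edges that have an arc in $B_k$ or in $C_k^-$. Compute a $(1+\epsilon)$-approximate matching $M$ of $H$. Then scan $M$ and discard the edges that are absent from the current graph. From the start of this scan, also discard from $M$ every edge that is deleted from $G$.

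For $i\ge2$, the new arcs in Step 1 are found from the update log. A job stores prices only for the vertices touched by its batch, and other prices are looked up in its ancestors. An output is kept while its descendants need it. Nothing more than $O(P_1)$ updates old is ever read, so older data can be recycled.

**Budgets.** A job at level $i$ has a time budget of $\nu\beta_{i-1}L$, where $L=\mathrm{poly}(k,1/\epsilon,\log n)$ is fixed in Lemma 4.3. The job *fails* if it exceeds this budget or if its parent failed. A failed job at level $k$ outputs the empty matching.

### 4.2 Analysis

The first lemma says that the prices cover the dropped arcs, that the weights pay for the prices, and that no vertex is overloaded.

**Lemma 4.1.** Consider a job at level $i\le K$ that does not fail. Then $F_i\subseteq C_i$, all arcs of $C_i$ lie in $\hat G_{t_i}$ and have multiplicity at most $2$, and:

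- **(I1)** Every arc $uv\in\hat G_{t_i}\setminus F_i$ has $y^i_u+y^i_v\ge1-1/N$.
- **(I2)** $|C_i|/\beta_i\ge\sum_vy^i_v-8(i-1)\nu/b$.
- **(I3)** $\deg_{C_i}(v)/\beta_i\le y^i_v+\rho_k-1+6\epsilon$ for every $v$.

*Proof.* The first assertions hold by construction, since Proposition 2.3 returns a simple graph. For the rest we use induction along the ancestors of the job.

For (I1), an arc of $B_i\setminus F_i$ is covered by (P1). An arc of $\hat G_{t_i}\setminus B_i$ lies in $\hat G_{t_{i-1}}\setminus F_{i-1}$. It was covered by $y^{i-1}$, and $y^i\ge y^{i-1}$.

For (I2), the case $i=1$ is (P2). For $i\ge2$, each update accounts for at most four arc copies of $C_{i-1}$, so (4) gives
$$\frac{|C_i^-|}{\beta_{i-1}}\ge\frac{|C_{i-1}|-8P_{i-1}}{\beta_{i-1}}=\frac{|C_{i-1}|}{\beta_{i-1}}-\frac{8\nu}{b}.\tag{5}$$
Since $\beta_{i-1}=D\beta_i$, Proposition 2.3 gives $|C_i|/\beta_i\ge|C_i^-|/\beta_{i-1}+|F_i|/\beta_i$. Now apply (P2).

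For (I3), Proposition 2.3 gives
$$\frac{\deg_{C_j}(v)}{\beta_j}\le\frac{\deg_{C_{j-1}}(v)}{\beta_{j-1}}+\frac{\deg_{F_j}(v)+1}{\beta_j}.$$
Let $z_j\in[y_v^{j-1},y_v^j]$ be the value given by (P3) at level $j$, and let $z_0=0$. Then $z_{j-1}\le y_v^{j-1}\le z_j$. So the $z_j$ form the beginning of a path in $Y$, which we complete by staying at $z_i$. Summing over the levels and using Lemma 3.4,
$$\frac{\deg_{C_i}(v)}{\beta_i}\le\sum_{j\le i}\Big[(z_j-z_{j-1})(1+r_j(z_j))+\frac2b+\frac\epsilon k\Big]\le z_i+(\rho_k-1+4\epsilon)+2\epsilon.$$
Finally, $z_i\le y_v^i$. ∎

These invariants imply that $H$ is a good sparsifier.

**Lemma 4.2.** If a job at level $k$ does not fail, then
$$\mu(H)\ge\frac{1-\epsilon}{\rho_k+6\epsilon}\Big((1-\epsilon)\,\mu(G_{t_k})-\epsilon\nu\Big).$$

*Proof.* For a vertex $v$ of $G$, let $\bar y_v=(y^K_{v'}+y^K_{v''})/2$. For an edge $e$, let $x_e$ be the number of copies of its arcs in $C_k^-$, divided by $2\beta_K$. Then $x$ is supported on $H$, and $x_e\le2/b\le\epsilon^2$. Inequality (5) also holds for $i=k$. Together with (I2) and (I3), it gives
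$$\sum_ex_e\ge\sum_v\bar y_v-\epsilon\nu,\qquad\sum_{e\ni v}x_e\le\bar y_v+\rho_k-1+6\epsilon.$$

Let $M^*$ be a maximum matching of $G_{t_k}$. For each $uv\in M^*\cap H$, increase $x_{uv}$ by $1-\max(\bar y_u,\bar y_v)$. Every vertex now has load at most $\rho_k+6\epsilon$.

If $uv\in M^*\setminus H$, then neither of its arcs is in $B_k$. So both lie in $\hat G_{t_K}\setminus F_K$, and (I1) gives $\bar y_u+\bar y_v\ge1-\epsilon$. The new total weight is therefore at least
$$\sum_{uv\in M^*\cap H}\big(\bar y_u+\bar y_v+1-\max(\bar y_u,\bar y_v)\big)+\sum_{uv\in M^*\setminus H}(\bar y_u+\bar y_v)-\epsilon\nu\ \ge\ (1-\epsilon)|M^*|-\epsilon\nu.$$
Dividing the weights by $\rho_k+6\epsilon$ gives a fractional matching in $H$ whose values outside $M^*$ are at most $\epsilon^2$. Proposition 2.2 completes the proof. ∎

It remains to show that the budgets suffice whenever this structure is needed.

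**Lemma 4.3.** There is $L=\mathrm{poly}(k,1/\epsilon,\log n)$ such that, whenever $\mu(G_t)<2\nu$, no job in the chain at time $t$ fails.

*Proof.* The graph $G_t$ has a vertex cover of size less than $4\nu$, so $\hat G_t$ has one of size less than $8\nu$. We argue by induction on the level.

By (4), $G_{t_1}$ has at most $4\nu\Delta+4P_1\le8\nu\beta_0$ edges. This bounds the input of the job at level $1$.

Suppose that the job at level $i\le K$ does not fail. By (I3) and $\rho_k\le2$, all degrees in $C_i$ are at most $3\beta_i$. At most $4(t-t_i)\le16P_i$ arc copies of $C_i$ are absent from $\hat G_t$, and all the others meet the cover. Hence
$$|F_i|\le|C_i|\le24\nu\beta_i+16P_i\le40\nu\beta_i.$$
The job at level $i+1$ reads these sets and at most $2P_i$ logged updates, so its input has size $O(\nu\beta_i)$.

By Lemma 3.5 and Propositions 2.1 and 2.3, each job spends $\mathrm{poly}(k,1/\epsilon,\log n)$ time per input item. A suitable $L$ therefore keeps every job in the chain within budget. ∎

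## 5 Putting It All Together

*Proof of Theorem 1.1.* The bound on $\rho_k$ is Lemma 3.3. We compute the table of Lemma 3.4 once, charging it to the first update. We run the structure of Section 4 for each of the $O(\log n)$ powers of two $\nu\le n$. After each update we return the largest of the matchings held by their most recently finished level-$k$ jobs. By Step 3, each of these is a matching of the current graph.

**Approximation ratio.** Suppose $\mu(G_t)\ge1$, and take $\nu$ with $\nu\le\mu(G_t)<2\nu$. By Lemma 4.3, no job in this structure's chain fails. By (4), at most $2\epsilon\nu$ updates have occurred since $t_k$. So $\mu(G_{t_k})\ge\mu(G_t)-2\epsilon\nu$, and at most $2\epsilon\nu$ edges have been discarded from $M$. Lemma 4.2 now gives
$$|M|\ge\frac{\mu(H)}{1+\epsilon}-2\epsilon\nu\ge(1-O(\epsilon))\frac{\mu(G_t)}{\rho_k}.$$

**Running time.** At each level, one job runs at a time. Its work per update is at most
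$$O(\nu\beta_{i-1}L/P_i)=O(bDL/\epsilon),$$
whether or not it fails. Summing over levels and over values of $\nu$ gives worst-case update time $\Delta^{1/k}\cdot\mathrm{poly}(k,1/\epsilon,\log n)$.

If $\sqrt m<\Delta$, we run the algorithm on the subgraph $G'$ of Proposition 2.4. This replaces $\Delta$ by $O(\sqrt m/\epsilon^2)$ and loses another factor $1+O(\epsilon)$. Rescaling $\epsilon$ by a constant proves the theorem. ∎

## Appendix A: Omitted Proofs of Section 2

*Proof of Proposition 2.2.* By Edmonds' theorem [Edm65], a fractional matching is a convex combination of matchings if every odd set $S$ spans weight at most $(|S|-1)/2$. We check this for $(1-\epsilon)x$.

If $|S|>1/\epsilon$, then $S$ spans weight at most $(1-\epsilon)|S|/2\le(|S|-1)/2$. If $|S|\le1/\epsilon$, then $S$ contains at most $(|S|-1)/2$ edges of the exceptional matching. The other edges in $S$ have total $x$-weight at most $\epsilon^2\binom{|S|}2\le\epsilon(|S|-1)/2$. The claim follows since $(1-\epsilon)(1+\epsilon)\le1$. ∎

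*Proof of Proposition 2.3.* It suffices to treat $D=2$ and iterate. Keep one copy of each double edge. Partition the single edges into trails: first walk from a vertex of odd remaining degree until stuck, for as long as such vertices exist, and then take closed trails. Each vertex is an end of at most one open trail, and closed trails have even length because the graph is bipartite.

Keep the first, third, fifth, … edges of each trail. This keeps at least half of the edges. It also keeps exactly one of the two edges in each passage through a vertex, which gives the degree bound. ∎

*Proof of Proposition 2.4.* Let $\Lambda=\lceil\sqrt{2m}/\epsilon^2\rceil$. Each vertex $v$ marks $\min(\Lambda,\deg v)$ of its edges, and $G'$ consists of the edges marked by both endpoints. An update changes $O(1)$ marks, and we apply the resulting deletions before the insertions.

Let $U$ be the set of vertices of degree greater than $\Lambda$, so that $|U|\le2m/\Lambda\le\epsilon\Lambda$. Vertices outside $U$ mark all their edges. Hence each vertex of $U$ has at least $(1-\epsilon)\Lambda$ edges in $G'$ that leave $U$. Give these edges weight $1/\Lambda\le\epsilon^2$. Give weight $1-\epsilon$ to the edges of a maximum matching of $G$ that avoid $U$.

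Vertices in $U$ have load at most $1$, and the others have load at most $1-\epsilon+|U|/\Lambda\le1$. The total weight is at least $(1-\epsilon)\mu(G)$. Now apply Proposition 2.2. ∎

## Appendix B: The Value of $\rho_k$

We prove Theorem 1.3. The equality $\rho_2=3/2$ follows from Lemmas 3.3 and B.2. The asymptotic formula follows from Lemmas B.2 and B.3.

### B.1 Three levels

**Lemma B.1.** $\rho_3\le(5+\sqrt2)/4$.

*Proof.* Let $a_1=1-1/\sqrt2$ and $a_2=a=2\sqrt2-2$, and take the schedule
$$r_i(y)=\frac{1-a_i(2y-1)}{1+a_i(2y-1)}.$$
For a path, write $x_i=2y_i-1$ and $q_i=1+ax_i>0$. One plus the cost of the path equals
$$\frac{1+x_1}{1+a_1x_1}+\frac{x_2-x_1}{q_2}+\frac{1-x_2}{2}.$$

Let $u=\sqrt{q_1}$, so that $u\ge\sqrt{1-a}=\sqrt2-1$. By AM–GM, the last two terms sum to
$$\frac12+\frac{3/2-q_1/q_2-q_2/2}{a}\le\frac12+\frac{3/2-\sqrt2\,u}{a}.$$
The first term equals $1+\frac{u^2-1}{a(\sqrt2+(u^2-1)/2)}$. This is at most $1+\sqrt2(u-1)/a$, because
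$$\sqrt2(u-1)\Big(\sqrt2+\frac{u^2-1}2\Big)-(u^2-1)=(u-1)^2\Big(\frac{u+1}{\sqrt2}-1\Big)\ge0.$$
The total is therefore at most $3/2+(3/2-\sqrt2)/a=(5+\sqrt2)/4$. ∎

### B.2 No schedule does much better

**Lemma B.2.** For even $k$, $\rho_k\ge2-2/(k+2)$. For all $k\ge2$, $\rho_k\ge2-2/(k+1)$.

*Proof.* Dropping the last function of a schedule does not increase its cost, so $\rho_k$ is nondecreasing in $k$. It thus suffices to treat $k=2q$. Fix a schedule of cost $\gamma$.

For $\alpha,\beta\in\{1,\dots,q\}$, let $i=k+1-\alpha-\beta$. Let $p(\alpha,\beta)$ be the supremum of the $y$ with $r_i(y)\ge\alpha/\beta$, or $0$ if there is none. For every $y\in(0,1)$, the product condition gives $r_i(y)\ge\alpha/\beta$ or $r_i(1-y)\ge\beta/\alpha$. Hence
$$p(\alpha,\beta)+p(\beta,\alpha)\ge1.$$

Fix $\beta$ and $\eta>0$. We build a path through the consecutive steps given by $\alpha=q,q-1,\dots,1$. If the path is below $p(\alpha,\beta)-\eta$ at such a step, move it to a point $y\ge p(\alpha,\beta)-\eta$ with $r_i(y)\ge\alpha/\beta$. Otherwise leave it in place. Let $X_\alpha$ be its position after this step, with $X_{q+1}=0$. Then
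$$\gamma\ge\sum_{\alpha=1}^q(X_\alpha-X_{\alpha+1})\frac\alpha\beta=\frac1\beta\sum_{\alpha=1}^qX_\alpha\ge\frac1\beta\sum_{\alpha=1}^q\big(p(\alpha,\beta)-\eta\big).$$
Multiply by $\beta$, sum over $\beta$, and let $\eta\to0$. This gives $\gamma\,q(q+1)/2\ge q^2/2$, that is, $\gamma\ge1-2/(k+2)$. ∎

### B.3 An asymptotically optimal schedule

**Lemma B.3.** For every $\lambda\in(0,2)$ and all sufficiently large $k$, $\rho_k\le2-\lambda/(k-1)$.

*Proof.* **The shape.** Let $I=\Phi'\circ\Phi^{-1}$ be the Gaussian isoperimetric profile, where $\Phi$ is the standard normal distribution function. Then $I'=-\Phi^{-1}$, $II''=-1$ and $\int_0^1I'^2=1$. For small $\eta>0$, put
$$w(y)=I(\eta+(1-2\eta)y)-I(\eta),\qquad E=\int_0^1w'^2,\qquad J=\int_0^1\sqrt{w|w''|}.$$
The function $w$ is smooth on $[0,1]$, is symmetric about $1/2$, vanishes at both ends, and has $w''<0$. We have $E\le1$. As $\eta\to0$, $w|w''|\to1$ pointwise on $(0,1)$, so $\liminf J\ge1$ by Fatou's lemma. Fix $\eta$ and $\delta>0$ such that $\lambda':=\lambda+2\delta<2J^2/E$.

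**The amplitude.** Choose $u_0\in(\lambda',2J^2/E)$. Define $a(\tau)>0$ for $\tau\in[0,1]$ by
$$\lambda'+\frac{Ea(\tau)^2}2=\Big(\frac1{u_0}-\frac{E\tau}{2J^2}\Big)^{-1}.$$
Then $a$ is smooth and $a'>0$. Differentiating gives $J\sqrt{2aa'}=\lambda'+Ea^2/2$. So the continuous functions
$$S(\tau,y)=\sqrt{2aa'\,w|w''|},\qquad f(\tau,y)=S-\frac{a^2w'^2}{2}$$
satisfy $\int_0^1f\,dy=\lambda'$ for every $\tau$.

Let $p(\tau,y)$ be a polynomial within $\delta/2$ of $f$ on $[0,1]^2$, and set $v(\tau,y)=\int_0^yp-y\int_0^1p$. Then $v$ vanishes at $y=0$ and $y=1$, and
$$\partial_yv\le f-\lambda-\delta.$$
By concavity, $w(y)=\Omega(\min(y,1-y))$. Hence both $|v|$ and $|\partial_\tau v|$ are $O(w(y))$.

**The schedule.** Let $h=K^{-1/2}$ and $\tau_i=i/K$, and define
$$r_i(y)=\exp\big(h\,a(\tau_{i-1})\,w'(y)\big),\qquad c_i(y)=(1-\lambda h^2)(1-y)-h\,a(\tau_i)\,w(y)+h^2v(\tau_i,y).$$
Since $w'$ is decreasing and $w'(1-y)=-w'(y)$, the $r_i$ form a schedule. Also $c_0(0)=1-\lambda/K$, and $c_K\ge0$ for small $h$. By Observation 3.2, it remains to verify (1).

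Evaluate $a$, $a'$ and $S$ at $\tau_{i-1}$. Uniformly in $i$ and $y$,
$$\begin{aligned}
-c_{i-1}'(y)&\ge r_i(y)+h^2\big(\delta-S-O(h)\big),\\
c_{i-1}''(y)&=h\,a|w''(y)|+O(h^2),\\
c_{i-1}(y)-c_i(y)&=h^3a'w(y)\,(1+O(h)).
\end{aligned}$$
Let $d=y-s\ge0$. By Taylor's theorem, for some $\xi\in[s,y]$,
$$c_{i-1}(s)-c_i(y)-d\,r_i(y)\ \ge\ dh^2\big(\delta-S-O(h)\big)+\frac{d^2}2c_{i-1}''(\xi)+h^3a'w(y)\,(1-O(h)).$$

If $d\ge\sqrt h$, the middle term is $\Omega(dh^{3/2})$, which exceeds $dh^2S$ for small $h$. If $d<\sqrt h$, then $c_{i-1}''(\xi)=h\,a|w''(y)|\,(1+O(\sqrt h))$. By AM–GM, the last two terms then sum to at least $dh^2S\,(1-O(\sqrt h))$. In both cases the right-hand side is nonnegative for small $h$, which proves (1). ∎
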